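\documentclass{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\cxi{\mathbf{i}}
\def\bx{\mathbf{x}}
\def\CC{\mathbb{C}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\sC{\mathsf{C}}
\def\sD{\mathsf{D}}
\def\sG{\mathsf{G}}
\def\sJ{\mathsf{J}}
\def\st{\mathsf{s}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Coeff}{Coeff}

\title[Bethe ansatz for the quantum hierarchy of elliptic curves]{Mirror symmetry and Bethe ansatz for the quantum integrable hierarchy of elliptic curves}
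\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the spectral problem for the primary Hamiltonians and the generating Hamiltonian of the quantum double ramification hierarchy of an elliptic curve. On the Fock space of degree $n$ their joint eigenvalues are given by the relative equilibria of the $n$-particle elliptic Ruijsenaars--Schneider system, and this Bethe ansatz is complete. We deduce this from a mirror theorem, which identifies the equivariant quantum connection of the Hilbert scheme of $n$ points on $E\times\CC$ with the Gauss--Manin connection of an elliptic Selberg integral. In particular, the hierarchy is not quantum Miura trivial.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The quantum double ramification (DR) hierarchy \cite{BR} assigns a family of commuting operators to a cohomological field theory. Rossi, Shadrin and Singh \cite{RSS} computed it for the Gromov--Witten theory of an elliptic curve $E$, using intersection numbers found by Oberdieck and Pixton \cite{OP}. The classical limit of this system is essentially trivial, while the quantum correction is a nonlinear expression with quasimodular coefficients. They asked whether a change of coordinates removes this correction and, if not, which known integrable model it describes.\\

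In this paper we answer both questions. The hierarchy acts on a Fock space $\bigoplus_n\cF_n$ with finite dimensional summands. It is generated recursively by one Hamiltonian $\overline G_{1,1}$, and $\overline G_{4,0}$ is its only primary Hamiltonian with a quantum correction. Let $q=e^\tau$ be the degree parameter and $z=\cxi\varepsilon$ the dispersion parameter, and consider the function
\begin{equation*}
W=\sum_{1\leq i<j\leq n}\log\big(\wp(z)-\wp(x_i-x_j)\big)
\end{equation*}
of $n$ points on the mirror curve $\CC^*/q^{\mathbb Z}$. We prove that, up to an explicit normalization, the joint eigenvalues of $\overline G_{1,1}$ and $\overline G_{4,0}$ on $\cF_n$ are exactly the values of $(\partial_zW,\partial_\tau W)$ at the critical points of $W$ (Theorem~\ref{thm:spectrum}). This holds for all $n$, all $\tau$ and all non-torsion $z$. The critical points are the configurations that move rigidly in the classical elliptic Ruijsenaars--Schneider system \cite{RS} with coupling $z$. The spectrum shows that the quantum correction cannot be conjugated away (Corollary~\ref{cor:miura}).\\

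Behind this is a mirror theorem (Theorem~\ref{thm:mirror}). The whole space $\cF_n$, fermions included, is the cohomology of a complex of logarithmic forms twisted by $e^{\beta W}$, and the two Hamiltonians are the matrices of its Gauss--Manin connection. By the formula of \cite{OP}, the same operators give equivariant quantum multiplication by divisors on the Hilbert scheme $(E\times\CC)^{[n]}$. We thus obtain a Landau--Ginzburg mirror of this variety and the spectrum of these multiplication operators.\\

For $(\CC^2)^{[n]}$ the analogous operator was computed in \cite{OkP} and related to the quantum intermediate long wave equation and its Bethe ansatz in \cite{BSTV}. For Nakajima quiver varieties in general, Bethe equations and integral solutions come from quasimaps \cite{AO}. The variety $(E\times\CC)^{[n]}$ lies outside this class, and its quantum cohomology is not semisimple. The closest earlier results are the operator formulas of \cite{OP,RSS} and the toroidal superalgebra action of DeHority \cite{DeH}. To our knowledge, neither the spectrum nor a mirror was known.\\

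Several of our tools come from elsewhere. The logarithmic complex is modelled on the one of Schechtman and Varchenko \cite{SV} and on the shuffle algebras of Feigin and Odesskii \cite{FO}. We compute with the Kronecker forms of the elliptic KZB connection \cite{LR,CEE,BL,FM} and with a quotient similar to the K\v{r}\'{\i}\v{z} model \cite{Kr}. The passage from integrals to Bethe vectors follows \cite{RV}. The proof of completeness uses Wronskians as in \cite{MV} and the linear problem of \cite{KZ}. The main new steps are the identification of the differential of the K\v{r}\'{\i}\v{z}-type quotient with the cubic Hamiltonian, a rigidity argument that recovers all the higher terms from it, and the proof that collisions of particles give no further eigenvalues.\\

Some questions remain. The higher Hamiltonians preserve the generalized eigenspaces of $\overline G_{1,1}$ and $\overline G_{4,0}$, but we compute neither their eigenvalues nor the dimensions of these spaces. We expect the former to be encoded in the Bloch multipliers of the wave function of Section~\ref{sec:collisions}.

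\subsection*{Conventions and Notations}
\begin{itemize}
\item We write $\cxi=\sqrt{-1}$, $z=\cxi\varepsilon$ and $q=e^\tau$ with $\operatorname{Re}\tau<0$. Thus our $\tau$ is $2\pi\cxi$ times the one of \cite{RSS}.
\item $E_\tau=\CC/(2\pi\cxi\mathbb Z+\tau\mathbb Z)$ has Weierstra\ss{} function $\wp$ and theta function
\[
\theta(x)=(e^{x/2}-e^{-x/2})\prod_{m\geq1}\frac{(1-q^me^x)(1-q^me^{-x})}{(1-q^m)^2},\qquad \wp(z)-\wp(x)=\frac{\theta(x+z)\theta(x-z)}{\theta(x)^2\theta(z)^2}.
\]
\item $\sG_k=-\frac{B_k}{2k}+\sum_{m\geq1}\sigma_{k-1}(m)q^m$ for even $k$, and $\sG_k=0$ for odd $k$.
\item Brackets are supercommutators. Wedge signs are often omitted. We fix $n\geq1$.
\end{itemize}

\section{The quantum hierarchy on Fock space}

The purpose of this section is to rewrite the Hamiltonians of \cite{RSS} as a connection of KZB type.

\subsection{Hamiltonians}
The fields $u^\alpha=\sum_kp^\alpha_ke^{\cxi kx}$ are even for $\alpha=1,4$ and odd for $\alpha=2,3$. The nonzero brackets are $[p^1_k,p^4_{-k}]=[p^3_k,p^2_{-k}]=\cxi\hbar k$, and products are normally ordered, with positive modes on the right. By \cite[Proposition 2.4]{RSS} the potential of the hierarchy is
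\begin{multline*}
\overline G=\int\Big[\frac{(u^1)^2u^4}2+u^1u^2u^3\\
+\cxi\hbar\sum_{g\geq1}\varepsilon^{2g-2}\Coeff_{\delta^{2g-2}}\Big(\big(\mathcal S_\delta u^1_x\,\mathcal S_\delta u^4_x+\mathcal S_\delta u^2_x\,\mathcal S_\delta u^3_x\big)e^{(\mathcal S_\delta u^4)\partial_\tau}\Big)\sG_{2g}\Big]dx,
\end{multline*}
where $\mathcal S_\delta=\sinh(\frac12\delta\partial_x)/(\frac12\delta\partial_x)$. The Hamiltonians
\[
\overline G_{\alpha,0}=\frac{\partial\overline G}{\partial u^\alpha},\qquad
\overline G_{1,1}=\Big(\varepsilon\partial_\varepsilon+2\hbar\partial_\hbar+\sum_{\alpha,s}u^\alpha_s\frac{\partial}{\partial u^\alpha_s}-2\Big)\overline G
\]
commute, and $\overline G_{1,1}$ determines all the others \cite{BR}. We set the central modes $p^\alpha_0$ to zero.

Let $\cF$ be the free supercommutative algebra on even generators $a_k,b_k$ and odd generators $\xi_k,\eta_k$, $k\geq1$. Let $N_k$ count the generators with subscript $k$, and let $\cF_n$ be the subspace where $\sum_kkN_k=n$. We put $(p^1,p^2,p^3,p^4)=(\frac{\cxi\hbar}zP^1,\cxi\hbar P^2,P^3,zP^4)$, where for $k>0$
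\begin{align*}
P^1_{-k}&=b_k,&P^2_{-k}&=\xi_k,&P^3_{-k}&=k\eta_k,&P^4_{-k}&=-ka_k,\\
P^1_{k}&=-\partial_{a_k},&P^2_{k}&=-\partial_{\eta_k},&P^3_{k}&=k\partial_{\xi_k},&P^4_{k}&=k\partial_{b_k}.
\end{align*}

Let $\sigma,\bar\sigma$ be odd variables, and let $\int_\sigma$ extract the coefficient of $\sigma\bar\sigma$. For $k\neq0$ define
\[
U_k=P^1_k+\sigma P^2_k-\bar\sigma P^3_k+\sigma\bar\sigma P^4_k,\qquad
\Phi_k=k^{-1}P^4_k+\sigma P^2_k+\bar\sigma P^3_k+k\sigma\bar\sigma P^1_k,
\]
and let $U_0=\Phi_0=0$. Then
\begin{equation}\label{eq:super}
[U_k(\sigma),U_{-k}(\sigma')]=-[\Phi_k(\sigma),\Phi_{-k}(\sigma')]=k(\sigma-\sigma')(\bar\sigma-\bar\sigma').
\end{equation}
The right-hand side vanishes on the diagonal, so a monomial in the $U_k$, or in the $\Phi_k$, needs no normal ordering. It also has square zero, so only single contractions contribute to the commutator of two such monomials.

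Write $(\Phi^c)_k=\sum_{k_1+\dots+k_c=k}\Phi_{k_1}\cdots\Phi_{k_c}$, and similarly for $U$. Define
\begin{gather*}
L=-\sum_{k>0}b_k\partial_{a_k},\qquad Y=\frac16\int_\sigma(U^3)_0=\sum_{i+j+k=0}{:}\,\tfrac12P^1_iP^1_jP^4_k+P^1_iP^2_jP^3_k\,{:}\,,\\
V=\sum_{\substack{g\geq1,\ m\geq2\\k_1+\dots+k_m=0}}\frac{z^{2g-2+m}}{m!}\,\partial_\tau^{m-2}\sG_{2g}\,\Coeff_{\delta^{2g-2+m}}\Big(\prod_{i=1}^m(e^{k_i\delta/2}-e^{-k_i\delta/2})\Big)\int_\sigma\Phi_{k_1}\cdots\Phi_{k_m}.
\end{gather*}
Substituting the modes, and using $-k_1\sum_{j>1}k_j=k_1^2$, we find $\overline G=\frac{\hbar^2}{\varepsilon^2}(zY+V)$ and
\[
\overline G_{1,1}=\frac{\hbar^2}{\varepsilon^2}\,z\,(Y+\partial_zV),\qquad\overline G_{4,0}=\frac{\hbar^2}{\varepsilon^2}(L+\partial_\tau V).
\]
Moreover $\overline G_{1,0}=\cxi\hbar n$ on $\cF_n$, while $\overline G_{2,0}$ and $\overline G_{3,0}$ are multiples of the nilpotent operators
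\[
\sJ_2=\sum_kk(b_k\partial_{\xi_k}-\eta_k\partial_{a_k}),\qquad\sJ_3=\sum_k(b_k\partial_{\eta_k}+\xi_k\partial_{a_k}).
\]
Our object of study is the $\operatorname{End}(\cF_n)$-valued form
\begin{equation}\label{eq:C}
\sC=\sC_zdz+\sC_\tau d\tau=-\frac{\varepsilon^2}{\hbar^2}\Big(\overline G_{1,1}\frac{dz}z+\overline G_{4,0}\,d\tau\Big)+n\,d\log z-n^2d\log\theta(z).
\end{equation}
It satisfies $d\sC=0$ and, since the Hamiltonians commute, $\sC\wedge\sC=0$.

\subsection{Kronecker forms}
Consider the Kronecker function
\[
F(x,\alpha)=\frac{\theta(x+\alpha)}{\theta(x)\theta(\alpha)}=\frac1\alpha+\sum_{j\geq0}A_{j+1}(x)\frac{\alpha^j}{j!}.
\]
We use the following classical facts, see \cite{Za,BL} and \cite[Section 3]{OP}. We have $F(x+\tau,\alpha)=e^{-\alpha}F(x,\alpha)$, the heat equation $\partial_\tau F=\partial_x\partial_\alpha F$, and Fay's identity
\[
F(x,\alpha)F(y,\alpha')=F(x+y,\alpha)F(y,\alpha'-\alpha)+F(x,\alpha-\alpha')F(x+y,\alpha').
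\]
Furthermore $A_{j+2}(0)=-2\sG_{j+2}$ and
\begin{equation}\label{eq:Zagier}
A_{j+1}=\frac{\delta_{j0}}x+\partial_x\mathsf f_j+(\text{polynomial in $x$ of degree}<j),\qquad\mathsf f_j=-2\sum_{g\geq1}\frac{x^{2g+j}}{(2g+j)!}\partial_\tau^j\sG_{2g}.
\end{equation}
Note that $\mathsf f_0=\log(\theta(x)/x)$ and $\partial_\tau\mathsf f_j=\partial_x\mathsf f_{j+1}$.

To each coordinate $x$ we attach an auxiliary variable $r_x$, and we put $\nu_x=dr_x$ and $\vartheta_x=dx-r_xd\tau$. These symbols are extended linearly to linear combinations of coordinates. Define one-forms $\omega_j(x)$ by
\[
\omega(x,\alpha)=e^{r_x\alpha}(F\,dx+\partial_\alpha F\,d\tau)=-\frac{d\tau}{\alpha^2}+\frac{\vartheta_x}\alpha+\sum_{j\geq0}\omega_j(x)\frac{\alpha^j}{j!},
\]
and put $\omega_j(0)=-2\sG_{j+2}d\tau$. They are invariant under $x\mapsto x+2\pi\cxi$ and $(x,r_x)\mapsto(x+\tau,r_x+1)$. The form $\omega_j(x)$ has a logarithmic pole at $x=0$ with residue $r_x^j$, and $\omega_j(-x)=(-1)^j\omega_j(x)$. The heat equation gives
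\begin{equation}\label{eq:d}
d\vartheta_x=d\tau\,\nu_x,\qquad d\omega_0(x)=\nu_x\vartheta_x,\qquad d\omega_j(x)=j\,\nu_x\,\omega_{j-1}(x)\quad(j\geq1).
\end{equation}
Fay's identity and its derivatives in $\alpha$ and $\alpha'$ are the three components of
\begin{equation}\label{eq:Fay}
\omega(x,\alpha)\,\omega(y,\alpha')=\omega(x+y,\alpha)\,\omega(y,\alpha'-\alpha)+\omega(x,\alpha-\alpha')\,\omega(x+y,\alpha').
\end{equation}
This remains true when $x$, $y$ or $x+y$ is zero: the poles along such a divisor cancel, and we may pull back to it.

\subsection{The connection form}
Define
\[
X=-\frac16\int_\sigma(\Phi^3)_0,\qquad R_{k,j}=\sum_{c+c'=j+2}\frac{(-1)^{c'}}{c!\,c'!}\int_\sigma(\Phi^c)_k(\Phi^{c'})_{-k}\qquad(k\in\mathbb Z,\ j\geq0).
\]
Only finitely many $R_{k,j}$ are nonzero on $\cF_n$, all with $|k|\leq n$. We have $R_{-k,j}=(-1)^jR_{k,j}$, $R_{k,0}=kN_k$ for $k>0$, and $R_{0,0}=-2n$.

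\begin{prop}\label{prop:KZB}
The form $\sC$ is the restriction to $r_z=0$ of
\[
\widehat\sC=\nu_zX-\vartheta_zY-d\tau\,L+\frac12\sum_{k\in\mathbb Z,\,j\geq0}\omega_j(kz)R_{k,j}-n^2\big(\omega_0(z)-\omega_0(0)\big).
\]
\end{prop}
\begin{proof}
If $\sum k_i=0$, then $\prod_i(e^{k_i\delta/2}-e^{-k_i\delta/2})=\sum_{I\subset\{1,\dots,m\}}(-1)^{m-|I|}\exp(\delta\sum_{i\in I}k_i)$. Hence $V=-\frac12\sum_{k,j}\mathsf f_j(kz)R_{k,j}$. The product vanishes to order $m=j+2$ at $\delta=0$, so $\sum_kk^cR_{k,j}=0$ for $c\leq j+1$. The polynomial terms in \eqref{eq:Zagier} therefore do not contribute to $dV$, and at $r_z=0$ we get $-dV=\frac12\sum\omega_j(kz)R_{k,j}-n\,dz/z$. Finally, $\omega_0(z)-\omega_0(0)=d\log\theta(z)$ at $r_z=0$.
\end{proof}

Let $S$ be the automorphism $a_k\mapsto b_k$, $b_k\mapsto-a_k$ of $\cF$. It conjugates $U_k(\sigma,\bar\sigma)$ to $-\Phi_k(-\sigma,\bar\sigma)$, so
\begin{equation}\label{eq:S}
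X=-SYS^{-1}.
\end{equation}
The operators $\sJ_2,\sJ_3$ generate an exterior algebra $\Lambda$. Together with their $S$-conjugates they generate a nondegenerate Clifford algebra on $\cF_n$, so $\cF_n$ is a free $\Lambda$-module.

We define the \emph{index} of $a_k,b_k,\xi_k,\eta_k$ to be $-1,1,0,0$, and the index of $d\tau,\vartheta,\nu,\omega_j$ to be $-2,-1,1,j$. Then $X,Y,L,R_{k,j}$ have indices $-1,1,2,-j$, the operators $\sJ_2,\sJ_3$ have index $1$, and $\widehat\sC$ has index $0$.

\begin{lemma}\label{lem:ad}
We have $[X,R_{k,j}]=-k(j+1)R_{k,j+1}$. The operators $X,Y,L,R_{k,j}$ commute with $\Lambda$.
\end{lemma}
\begin{proof}
By \eqref{eq:super}, $\operatorname{ad}X$ acts on polynomials in the $\Phi_k$ as the derivation $\Phi_k\mapsto-\frac k2(\Phi^2)_k$. It sends $(\Phi^c)_k/c!$ to $-kc\,(\Phi^{c+1})_k/(c+1)!$, which gives the first claim. Next, $[\sJ_2,\Phi_k]=-\partial_{\bar\sigma}\Phi_k$ and $[\sJ_3,\Phi_k]=\partial_\sigma\Phi_k$, so $\Lambda$ commutes with $X$ and $R_{k,j}$. It then commutes with $Y$ and $L$ because the Hamiltonians commute.
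\end{proof}

\begin{lemma}\label{lem:rigid}
Let $\Delta$ be an even endomorphism of $\cF_n$ that commutes with $Y$, with $\Lambda$ and with all $N_k$. If all homogeneous components of $\Delta$ have negative index, then $\Delta=0$.
\end{lemma}
\begin{proof}
For $i,j>0$ put
\[
Y^+_{ij}=\int_\sigma U_{-i}U_{-j}U_{i+j},\qquad Y^-_{ij}=\int_\sigma U_{-i-j}U_iU_j,\qquad M_{ij}=\int_\sigma U_{-i}U_{-j}U_iU_j.
\]
Up to factors, the $Y^\pm_{ij}$ are the joint eigencomponents of $Y$ under the operators $\operatorname{ad}N_k$, so they commute with $\Delta$. By \eqref{eq:super}, $[Y^+_{ij},Y^-_{ij}]$ equals $(i+j)M_{ij}$ plus multiples of $M_{i,i+j}$ and $M_{j,i+j}$. Since $M_{ij}=0$ on $\cF_n$ for $i+j>n$, descending induction on $i+j$ shows that $\Delta$ commutes with all $M_{ij}$. Now
\[
\sum_{k>0}U_{-k}U_k=L-\sigma\sJ_3-\bar\sigma\sJ_2+n\sigma\bar\sigma,\qquad\text{so}\qquad\sum_{i,j}M_{ij}=2nL-2\sJ_3\sJ_2.
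\]
Thus $\Delta$ commutes with $L$. But $L$ is the raising operator of an $\mathfrak{sl}_2$-triple whose weight is the index, so $\operatorname{ad}L$ is injective in negative index.
\end{proof}

\section{The mirror}

\subsection{Logarithmic forms along strings}\label{sec:strings}
Let $B$ be the set of $(z,\tau)$ such that $kz\neq0$ in $E_\tau$ for $1\leq k\leq n$. A \emph{forest} $\Gamma$ will mean a decomposition of $\{1,\dots,n\}$ into directed paths, called \emph{strings}; a string may be a single vertex. To an edge $e=(i\to j)$ we attach $\ell_e=x_j-x_i-z$. Let $E_\Gamma\subset E_\tau^n$ be defined by $\ell_e=0$ for $e\in\Gamma$. It is a product of copies of $E_\tau$, one for each string. Over $B$ it lies in no diagonal and in no divisor $\ell_e=0$ with $e\notin\Gamma$.

Let $\widetilde K$ be the sheaf on $E_\tau^n$ generated over the holomorphic forms by the products $\prod_{e\in\Gamma}d\log\theta(\ell_e)$, for all forests $\Gamma$. Filter it by the number $|\Gamma|$ of edges. Residues at generic points of the $E_\Gamma$ give
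\begin{equation}\label{eq:gr}
\operatorname{gr}\widetilde K^j=\bigoplus_\Gamma\Omega^{j-|\Gamma|}_{E_\Gamma}.
\end{equation}
Indeed, if a holomorphic form pulls back to zero on $E_\Gamma$, then its product with the generator of $\Gamma$ involves only proper subforests.

Let $K$ be the $S_n$-anti-invariant part of the direct image of $\widetilde K$ on $\Sym^nE_\tau$. Let $K_{\rm tot}$ be defined in the same way, using forms on the total space of the family over $B$.

Near a point $\bx\in E_\tau^n$ these sheaves have a simple model. Join $i$ and $j$ if $x_i-x_j\in\{0,\pm z\}$, and call the connected components \emph{clusters}. On a cluster we use coordinates $u_i$ with $x_i=y+m(i)z+u_i$ modulo the lattice, where the integer $m(i)$ is the \emph{height} of $i$. Let $\lambda_m$ be the number of points of height $m$. Then $W$ is the sum of a holomorphic function $W^{\rm reg}(u,z,\tau)$ and of one term
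\[
W_\lambda=\sum_{m(j)=m(i)+1}\log(u_i-u_j)-2\sum_{m(i)=m(j),\ i<j}\log(u_i-u_j)
\]
for each cluster. The sheaf $K$ is locally the external product of sheaves $K_\lambda$ on the spaces $\prod_m\Sym^{\lambda_m}\CC$. Sections of $K_\lambda$ are sums of antisymmetrizations, under $\prod_mS_{\lambda_m}$, of forms $\varphi\,\omega_\Gamma$. Here $\varphi$ is holomorphic, each edge of $\Gamma$ raises the height by one, and $\omega_\Gamma=\prod_{i\to j}d\log(u_i-u_j)$.

\begin{lemma}\label{lem:closed}
The sheaves $K$ and $K_{\rm tot}$ are preserved by $d$ and by $dW\wedge$.
\end{lemma}
\begin{proof}
Only the product with $dW_\lambda$ needs an argument. The terms of $dW_\lambda$ internal to a string kill $\omega_\Gamma$. Consider the terms linking two strings $I$ and $I'$; we omit the other strings from the notation. If $I$ and $I'$ have no common height, there is at most one such term, and it joins them into a string.

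Otherwise, write $t_m,t'_m$ for the coordinates of their vertices of height $m$. Let $\Gamma_m$ be obtained by exchanging the parts of $I$ and $I'$ above height $m$, and let $\rho_\Gamma=\prod_{i\to j}(u_i-u_j)^{-1}$. The product of the linking terms with $\omega_\Gamma$ is $\sum_m\kappa_m\,\mathrm{vol}$, where $\mathrm{vol}$ is a constant volume form on $\CC^{I\cup I'}/\CC$ and
\begin{align*}
\kappa_m&=\rho_\Gamma\Big(\frac1{t_m-t'_{m+1}}+\frac1{t_{m+1}-t'_m}-\frac1{t_m-t'_m}-\frac1{t_{m+1}-t'_{m+1}}\Big)\\
&=-\rho_{\Gamma_m}\Big(\frac1{t_m-t'_m}+\frac1{t_{m+1}-t'_{m+1}}\Big).
\end{align*}
Fractions involving a missing vertex are omitted, and in each case the second equality follows by clearing denominators.

For a common height $m$, let $\pi_m$ exchange $t_m$ and $t'_m$. It sends $\Gamma_m$ to $\Gamma_{m-1}$ and $\mathrm{vol}$ to $-\mathrm{vol}$. So the sum equals $\sum_m(\zeta_m+\pi_m^*\zeta_m)$, taken over the common heights, with $\zeta_m=\pm d\log(t_m-t'_m)\,\omega_{\Gamma_m}$. The antisymmetrization of $\varphi(\zeta_m+\pi_m^*\zeta_m)$ is that of $(\varphi-\pi_m^*\varphi)\zeta_m$. It lies in $K_\lambda$, because $(\varphi-\pi_m^*\varphi)\,d\log(t_m-t'_m)$ is holomorphic. The same argument applies to $K_{\rm tot}$.
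\end{proof}

For $\beta\in\CC^*$ we can therefore form the hypercohomology groups
\[
H_\beta=\mathbb H^*(\Sym^nE_\tau,(K,d+\beta\,dW\wedge)),\qquad H_\infty=\mathbb H^*(\Sym^nE_\tau,(K,dW\wedge)).
\]
Filter $K_{\rm tot}$ by the degree in $dz,d\tau$. The connecting maps define the Gauss--Manin connection on $H_\beta$ and a Higgs field on $H_\infty$.

\subsection{Global sections}
We now use forms in $x_1,\dots,x_n,z,\tau$ and $r_1,\dots,r_n,r_z$ that are polynomial in the $r$'s, and we work modulo $dz\wedge d\tau$. Let $\cA$ be the algebra generated by $d\tau$, by the forms $\vartheta$ and $\nu$, and by the $\omega_j(\ell)$ with $\ell=x_i-x_l+kz$, where $k\in\mathbb Z$ and $i=l$ is allowed.

Let $\cB$ be the subalgebra on the generators that do not involve any $x_i$ or $r_i$. It has a basis consisting of the products of $1$ or $\nu_z$ with one of
\[
1,\quad d\tau,\quad\vartheta_z,\quad\omega_j(kz)\ \ (k\geq1),\quad\omega_{2j}(0).
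\]
Their independence follows from the residues at torsion points and from the independence of $1,\sG_2,\sG_4,\dots$. The forms that are regular over $B$ make up the subalgebra $\cB_n$ where $k\leq n$.

\begin{lemma}\label{lem:basis}
The algebra $\cA$ is a free $\cB$-module and is graded by the index. Its relations are generated by \eqref{eq:Fay}, by the parity of the $\omega_j$ and by the relations of $\cB$. For non-torsion $z$, restriction to a fibre is injective on $\cA/\cB^{>0}\cA$.
\end{lemma}
\begin{proof}
Let $y,y'$ be of the form $x_l+kz$ with $l<i$. Apply \eqref{eq:Fay} to $x_i-y$ and $y'-x_i$. It rewrites a product of two factors of the form $\vartheta_i$ or $\omega_j(x_i-x_l+kz)$, $l<i$, as a sum of products with at most one such factor, and it preserves the index. Doing this for $i=n,n-1,\dots$, we see that $\cA$ is spanned over $\cB[\nu_1,\dots,\nu_n]$ by the monomials with at most one such factor for each $i$.

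These monomials are independent on a fibre with non-torsion $z$, by induction on $n$. Indeed, the coefficient of $dx_n$ in the last factor is either $1$ or a function with one pole $y$ and residue $(r_n-r_y)^j$, and the possible points $y$ are distinct. All the claims follow.
\end{proof}

For a string $I$ let $x_I=|I|^{-1}\sum_{i\in I}x_i$. We abbreviate $\vartheta_{x_I},\nu_{x_I},\vartheta_{\ell_e},\nu_{\ell_e}$ to $\vartheta_I,\nu_I,\vartheta_e,\nu_e$. A \emph{string monomial} of a forest $\Gamma$ is a product of
\begin{itemize}
\item one factor $\omega_j(\ell_e)$ or $\nu_e\omega_j(\ell_e)$, with $j\geq0$, for each edge $e$;
\item one factor $1$, $\vartheta_I$, $\nu_I$ or $\vartheta_I\nu_I$ for each string $I$.
\end{itemize}
It is \emph{pure} if every edge factor is $\omega_0(\ell_e)$. Let $\cK$ be the anti-invariant part of the $\cB_n$-span of the string monomials, and let $\cK^{\rm rel}=\cK/\cB_n^{>0}\cK$. Put $\sD=d+dW\wedge$, and note that
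\begin{equation}\label{eq:dW}
dW=\sum_{i\neq j}\big(\omega_0(x_j-x_i-z)-\omega_0(x_j-x_i)-\omega_0(z)+\omega_0(0)\big).
\end{equation}

\begin{lemma}\label{lem:global}
The operator $\sD$ preserves $\cK$. At every point of $B$, the complex $(\cK^{\rm rel},d+\beta\,dW\wedge)$ computes $H_\beta$, and $(\cK^{\rm rel},\sD)$ computes $H_\infty$.
\end{lemma}
\begin{proof}
The pair $(x,r_x)$ is a system of coordinates on the universal vector extension $E_\tau^\natural$. We use the standard fact that $H^*(E_\tau^\natural,\mathcal O)=\CC$ in the algebraic category, see \cite{FM}. Resolve $\widetilde K$ by tensoring it with the polynomial de Rham complex in $r_1,\dots,r_n$. The preimage of $E_\Gamma$ in $(E_\tau^\natural)^n$ is a product of one $E_\tau^\natural$ for each string and one affine line for each edge. By \eqref{eq:gr}, the terms of the resolution have no higher cohomology, and the string monomials form a basis of their global sections. By \eqref{eq:d}, on $\cA$ the full differential $d$ coincides with the differential in the $r$'s. This gives the last two claims once we know the first.

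Complete the string monomials to a $\cB$-basis of $\cA$, and expand $\sD\varphi$ in this basis for $\varphi\in\cK$. Suppose that some added basis vectors occur. Take those whose coefficients have the lowest degree, contract with vectors tangent to the base, and restrict to a very general fibre. By Lemma~\ref{lem:closed}, a nontrivial combination of added vectors is then a global section of the resolution, hence a combination of string monomials. This contradicts Lemma~\ref{lem:basis}. The coefficients of the string monomials in $\sD\varphi$ are regular over $B$, again by Lemma~\ref{lem:closed}.
\end{proof}

\subsection{Cutting and joining}
Let $\overline\cA$ be the quotient of $\cA$ by the differential ideal generated by all $\omega_j(\ell)$ with $j\geq1$ and all $\nu_\ell\,\omega_0(\ell)$. Write $[\ell]$ for the class of $\omega_0(\ell)$. Expanding \eqref{eq:Fay}, we see that $\overline\cA$ is defined by the relations
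\[
[\ell]=[-\ell],\qquad[\ell]\nu_\ell=[\ell]\vartheta_\ell=0,\qquad[\ell][\ell']=[\ell+\ell'][\ell']+[\ell][\ell+\ell'],
\]
and by the vanishing of the product of any two of $d\tau,\vartheta_z,[kz]$.

These relations preserve the partition of $\{1,\dots,n\}$ into the components of the graph formed by the factors $[\ell]$ of a monomial. As for Orlik--Solomon algebras, they are also compatible with the residue along an edge $e$. This residue kills monomials without the factor $[\ell_e]$, and sends $[\ell_e]\varphi$ to the restriction of $\varphi$ to $\ell_e=0$. Iterating, we get maps $\Res_\Gamma$, which separate the forests with a given partition. Hence the pure string monomials are independent over the image $\overline\cB_n$ of $\cB_n$, and $\Res_\Gamma$ extracts their coefficients in each partition.

To keep track of signs we multiply forms on the right by a product $\chi_1\cdots\chi_n$ of odd constants. This identifies anti-invariants with $S_n$-coinvariants. For the string $I=(1\to\dots\to k)$ put
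\[
\st_k=\chi_1\prod_{i=2}^k\big(\chi_i[x_i-x_{i-1}-z]\big),\qquad\xi_k=\st_k,\quad a_k=\vartheta_I\st_k,\quad b_k=\nu_I\st_k,\quad\eta_k=\vartheta_I\nu_I\st_k.
\]
Taking products on disjoint sets of vertices, we identify the image $\overline\cK$ of $\cK$ in $\overline\cA$ with $\overline\cB_n\otimes\cF_n$. Under this identification $\sJ_2$ is multiplication by $\sum_i\nu_i$ and $\sJ_3$ is contraction with $\sum_i\partial/\partial x_i$. These two operations define an action of $\Lambda$ on $\cK$ that supercommutes with $\sD$.

\begin{prop}\label{prop:cutjoin}
On $\overline\cK=\overline\cB_n\otimes\cF_n$ we have $\sD=d+\widehat\sC$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:global} the result of applying $\sD$ lies in $\overline\cK$, so it suffices to compute its residues $\Res_\Gamma$. The formula $d\vartheta_I=d\tau\,\nu_I$ contributes $-d\tau\,L$. There are three other contributions.

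\emph{Terms of $dW$ inside a string.} Let $\Gamma$ be a string of length $k$, and consider the terms $[x_j-x_i-z]-[x_j-x_i]$ of \eqref{eq:dW} with $i,j\in\Gamma$. The $k-1$ edges of $\Gamma$ kill $\st_k$. The other terms restrict on $E_\Gamma$ to
\[
\sum_{1\leq i\neq j\leq k}\big([(j-i-1)z]-[(j-i)z]\big)-(k-1)[0]=[kz]-k[z].
\]
A different ordering $\Gamma'$ of these vertices can have a nonzero residue only if it contains all but one edge of $\Gamma$. It is then a cyclic rotation, and only the edge $k\to1$ contributes. The form $[x_1-x_k-z]\st_k$ is cyclically invariant, so each of the $k-1$ rotations contributes $[kz]\st_k$. Adding the last two terms of \eqref{eq:dW}, we obtain
\[
\sum_{k>0}[kz]\,kN_k-n^2[z]+n(n-1)[0].
\]
This is the image of the last two terms of $\widehat\sC$.

\emph{Cutting.} Let $I,J$ be strings of lengths $i,j$, and put $k=i+j$ and $\rho=x_J-x_I$. Modulo the other edges, the edge $e$ from the end of $I$ to the start of $J$ has $\ell_e=\rho-kz/2$. By \eqref{eq:d}, $d\st_k=\sum_{i+j=k}\nu_e\vartheta_e\,\st_i\st_j$. Since $\st_i\st_j=-\st_j\st_i$, only the terms that are odd in $\rho$ survive:
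\[
d\st_k=\frac k2\sum_{i+j=k}(\vartheta_z\nu_\rho-\nu_z\vartheta_\rho)\,\st_i\st_j.
\]

\emph{Joining.} A term of $dW$ linking $I$ and $J$ has a nonzero residue only if it joins them end to start. There are two such terms. For a homogeneous polynomial $g$ in $\vartheta_I,\nu_I,\vartheta_J,\nu_J$, they send $g\,\st_i\st_j$ to
\[
(-1)^{|g|}\big(g|_{\rho=kz/2}-g|_{\rho=-kz/2}\big)\st_k=(-1)^{|g|}\,k\Big(\vartheta_z\frac{\partial g}{\partial\vartheta_\rho}+\nu_z\frac{\partial g}{\partial\nu_\rho}\Big)\Big|_{\rho=0}\st_k,
\]
where $x_{I\cup J}=(ix_I+jx_J)/k$ is kept fixed.

The coefficient of $\vartheta_z$ is therefore the sum of the derivation
\begin{align*}
\xi_k&\mapsto-\sum_{i+j=k}k\,b_i\xi_j,&a_k&\mapsto-\sum_{i+j=k}(j\,b_ia_j+i\,\eta_i\xi_j),\\
b_k&\mapsto-\sum_{i+j=k}\tfrac k2\,b_ib_j,&\eta_k&\mapsto-\sum_{i+j=k}j\,b_i\eta_j,
\end{align*}
and of the second order operator whose nonzero values on pairs of generators are
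\[
a_ia_j\mapsto ka_k,\quad a_ib_j\mapsto jb_k,\quad a_i\xi_j\mapsto j\xi_k,\quad a_i\eta_j\mapsto k\eta_k,\quad\xi_i\eta_j\mapsto ib_k.
\]
These are the terms of $-Y$ with one and with two positive modes, respectively. The cutting and joining formulas are invariant under $\vartheta\mapsto\nu$, $\nu\mapsto-\vartheta$. So the coefficient of $\nu_z$ is $-SYS^{-1}$, which is $X$ by \eqref{eq:S}.
\end{proof}

\subsection{The mirror theorem}
The operators $R_{k,j}$ with $j\geq1$ are invisible in $\overline\cK$. We now show that they are forced.

\begin{prop}\label{prop:lift}
There is a linear map $\Omega\colon\cF_n\to\cK$ that induces a quasi-isomorphism $(\cF_n,0)\to(\cK^{\rm rel},\sD)$ and satisfies, on $r_z=0$ and modulo $dz\wedge d\tau$,
\begin{equation}\label{eq:main}
\sD\,\Omega(v)=dz\wedge\Omega(\sC_zv)+d\tau\wedge\Omega(\sC_\tau v),\qquad v\in\cF_n.
\end{equation}
\end{prop}
\begin{proof}
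First, $(d+\widehat\sC)^2=0$ on $\cB_n\otimes\cF_n$. Indeed, the coefficients of $\nu_z\vartheta_z$ and $\nu_zd\tau$ vanish by Proposition~\ref{prop:cutjoin}, and those of $\nu_z\omega_j(kz)$ vanish by \eqref{eq:d} and Lemma~\ref{lem:ad}.

Let $\mathcal E=\sum_{j\geq2}\omega_j(0)\cK$. For $M=\cK$, $\cK/\mathcal E$ or $\overline\cK$, let $\mathcal H(M)$ be the complex of $\Lambda$-linear, index preserving maps $\varphi\colon\cF_n\to M$. Its differential is $\sD\varphi-(-1)^{|\varphi|}\varphi\,\widehat\sC$, where $\varphi$ is extended $\cB_n$-linearly. Writing $\cF_n=\Lambda\otimes\cF'$ with $\cF'$ homogeneous, we may view its elements as maps $\cF'\to M$. In particular $\mathcal H$ preserves surjections.

We claim that $\mathcal H(\cK/\mathcal E)\to\mathcal H(\overline\cK)$ is a quasi-isomorphism. We use four finite filtrations in turn.
\begin{itemize}
\item The degree in $dz,d\tau$ removes the terms $d\vartheta_I$ and all terms of $\widehat\sC$ except $\nu_zX$.
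\item The index on $\cF'$ removes $\nu_zX$, since $X$ has index $-1$ and $\Lambda$ has nonnegative index.
\item The degree in $dx_1,\dots,dx_n$ removes $dW$.
\item The number of edges removes the terms $d\omega_0(\ell_e)$.
\end{itemize}
For each forest, what remains is a tensor product of complexes. Each edge contributes the complex $\omega_j(\ell_e)\mapsto j\nu_e\omega_{j-1}(\ell_e)$, whose cohomology is spanned by $\omega_0(\ell_e)$. On the factor coming from the base, the kernel of the projection to $\overline\cB_n$ is spanned by the $\omega_{j+1}(kz)$ and $\nu_z\omega_j(kz)$ with $k\geq1$, and it is acyclic. The claim follows from the K\"unneth formula. The last two filtrations show in the same way that $\cK^{\rm rel}\to(\cF_n,0)$ is a quasi-isomorphism.

By Proposition~\ref{prop:cutjoin} the inclusion $\cF_n\to\overline\cK$ is a cocycle. It lifts to a cocycle in $\mathcal H(\cK/\mathcal E)$, and then to an element $\Omega\in\mathcal H(\cK)$. The induced map to $\cK^{\rm rel}$ is a section of the projection, hence a quasi-isomorphism. We have
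\[
\sD\Omega-\Omega\,\widehat\sC=\sum_{j=2,4,\dots}\omega_j(0)\,\Psi_j.
\]
Applying the differential of $\mathcal H(\cK)$, we see that each $\Psi_j$ induces a $\Lambda$-linear map of index $-j$ from $\cF_n$ to the cocycles of $\cK^{\rm rel}$. So $\Psi_j=\Omega\Delta_j+\sD\Psi_j'$ in $\cK^{\rm rel}$, where $\Delta_j\in\operatorname{End}(\cF_n)$ is even, $\Lambda$-linear and of index $-j$. Replace $\Omega$ by $\Omega+\sum\omega_j(0)\Psi'_j$ and restrict to $r_z=0$. We obtain an equality of actual forms
\[
\sD\Omega=\Omega\,(\sC+\Delta\,d\tau)+dz\,d\tau\,\Xi,\qquad\Delta=-2\sum_j\sG_{j+2}\Delta_j,
\]
where on each fibre $\Xi$ takes values in $\cK^{\rm rel}$.

Apply $\sD$ once more. Since $\Omega$ is injective in cohomology, $d+\sC+\Delta\,d\tau$ is flat. So is $d+\sC$, and $\Delta$ does not depend on $z$; hence $[\Delta,\sC_z]=0$. By Proposition~\ref{prop:KZB},
\[
\sC_z=-Y+\sum_{k>0,\,j\geq0}kA_{j+1}(kz)R_{k,j}+\text{scalar}.
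\]
For fixed $\tau$ the functions $1$ and $A_{j+1}(kz)$ are linearly independent, because $A_{j+1}$ has residue $(-c)^j$ at the points of $c\tau+2\pi\cxi\mathbb Z$. So $\Delta$ commutes with $Y$ and with $R_{k,0}=kN_k$. By Lemma~\ref{lem:rigid}, $\Delta=0$.
\end{proof}

\begin{theorem}\label{thm:mirror}
For every $n\geq1$ and every $\beta\in\CC^*$, the bundle $H_\beta$ over $B$ with its Gauss--Manin connection is isomorphic to the trivial bundle with fibre $\cF_n$ and connection $d+\beta\sC$. The Higgs bundle $H_\infty$ is isomorphic to $(\cF_n,\sC)$.
\end{theorem}
\begin{proof}
The second statement follows from Lemma~\ref{lem:global} and Proposition~\ref{prop:lift}. For the first, let $\Omega^{(j)}$ be the part of $\Omega$ of degree $j$ in $\nu_1,\dots,\nu_n$, and put $\Omega_\beta=\sum_j\beta^{-j}\Omega^{(j)}$. On $r_z=0$ the operator $d$ raises this degree by one, while $dW\wedge$ preserves it. So $\Omega_\beta$ is a quasi-isomorphism to $(\cK^{\rm rel},d+\beta\,dW\wedge)$, and \eqref{eq:main} becomes $(d+\beta\,dW\wedge)\Omega_\beta=\beta\,\Omega_\beta\sC$.
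\end{proof}

In particular, put $r_i=\operatorname{Re}x_i/\operatorname{Re}\tau$, and let $\gamma$ be a flat family of compact twisted cycles in the complement of the divisors $x_i-x_j\in\{0,\pm z\}$. Then the elliptic Selberg integrals
\[
v\longmapsto\int_\gamma\prod_{i<j}\big(\wp(z)-\wp(x_i-x_j)\big)^\beta\,\Omega_\beta(v)
\]
are flat sections of the dual of $d+\beta\sC$.

Let $\CC^*$ act on the second factor of $E\times\CC$, and normalize the equivariant parameter to $1$. Following \cite{OP}, let $\mathsf E_\delta$ and $\mathsf E_{\rm pt}$ denote quantum multiplication on $(E\times\CC)^{[n]}$ by $c_1(\mathcal O^{[n]})$ and by the divisor associated with a point of $E$. We use their Novikov variables $p=e^z$ and $q=e^\tau$.

\begin{cor}\label{cor:hilb}
For every $\beta\in\CC^*$, the quantum connection $d+\beta(\mathsf E_\delta\,dz+\mathsf E_{\rm pt}\,d\tau)$ of $(E\times\CC)^{[n]}$ is the Gauss--Manin connection of the complex $K$ twisted by
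\[
\prod_{i\neq j}\Big(\frac{\theta(x_i-x_j+z)}{\theta(x_i-x_j)}\Big)^\beta=\theta(z)^{n(n-1)\beta}e^{\beta W}.
\]
\end{cor}
\begin{proof}
Identify the Nakajima operators $\mathfrak q_k$ of the unit, of a symplectic basis of $H^1(E)$ and of the point class with $P^4_{-k}$, $P^2_{-k}$, $P^3_{-k}$ and $-P^1_{-k}$. In this notation, the formulas of \cite[Section 2]{OP} give the classical multiplication operators $-Y-\frac12\sum k(k-1)N_k$ and $-L$. The quantum correction is the differential of their two-point operator $\mathsf Q^{\rm Hilb}$. Expanding their formula for $E\times\CC$ in $z$, and using $\sum_{c,d\geq1}(cd)^jc^{2g-1}q^{cd}=\partial_\tau^j(\sG_{2g}+\frac{B_{2g}}{4g})$, we get
\[
d\mathsf Q^{\rm Hilb}=-dV+n\,d\log\frac z{\theta(z)}+\frac12\sum_kk(k-1)N_k\,dz.
\]
Hence $\mathsf E_\delta\,dz+\mathsf E_{\rm pt}\,d\tau=\sC+n(n-1)\,d\log\theta(z)$, and Theorem~\ref{thm:mirror} applies.
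\end{proof}

\section{The Bethe ansatz}

In this section $z$ is not a torsion point of $E_\tau$.

\subsection{Bethe covectors}
The elliptic Ruijsenaars--Schneider system has equations of motion
\[
\ddot x_i=\sum_{j\neq i}\dot x_i\dot x_j\frac{\wp'(x_i-x_j)}{\wp(z)-\wp(x_i-x_j)}.
\]
We call $\bx$ an \emph{equilibrium} if $x_i-x_j\notin\{0,\pm z\}$ for $i\neq j$ and the rigid motion $x_i(t)=x_i+t$ is a solution. The second condition says that $\bx$ is a critical point of $W$:
\begin{equation}\label{eq:Bethe}
\sum_{j\neq i}\frac{\wp'(x_i-x_j)}{\wp(z)-\wp(x_i-x_j)}=0,\qquad i=1,\dots,n.
\end{equation}

\begin{prop}\label{prop:covector}
Let $\bx$ be an equilibrium. Let $\mathsf b_\bx(v)$ be the coefficient of $dx_1\cdots dx_n$ in $\Omega(v)$ at $\bx$, for any fixed values of $r_1,\dots,r_n$. Then $\mathsf b_\bx\in\cF_n^*$ is nonzero, and
\[
\mathsf b_\bx\circ\sC_z=\partial_zW(\bx)\,\mathsf b_\bx,\qquad\mathsf b_\bx\circ\sC_\tau=\partial_\tau W(\bx)\,\mathsf b_\bx.
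\]
\end{prop}
\begin{proof}
The part of \eqref{eq:main} of degree zero in the $\nu_i$ reads $dW\wedge\Omega^{(0)}=\Omega^{(0)}\sC$. At $\bx$ we have $dW=\partial_zW\,dz+\partial_\tau W\,d\tau$, which gives the two equations. The form $dx_1\cdots dx_n$ is a cocycle in $\cK^{\rm rel}$, so it equals $\Omega(v)+\sD\varphi$ for some $v$ and $\varphi$. The part of $\sD\varphi$ of degree zero in the $\nu_i$ vanishes at $\bx$, so $\mathsf b_\bx(v)=1$.
\end{proof}

To prove that these are all the eigenvalues we must control the cohomology of $(K,dW\wedge)$ where particles collide. We do this in two steps.

\subsection{The support of the Koszul complex}
Let $\mathcal L\subset T^*\Sym^nE_\tau$ be the closure of the graph of $dW$ over the open set where $x_i-x_j\notin\{0,\pm z\}$ for $i\neq j$.

\begin{prop}\label{prop:support}
If $(K,dW\wedge)$ is not exact at $\bx\in\Sym^nE_\tau$, then $(\bx,0)\in\mathcal L$.
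\end{prop}
\begin{proof}
Let $\mathcal G$ be the pullback of $K$ to $T^*\Sym^nE_\tau$ with differential $(dW-\mathsf t)\wedge$, where $\mathsf t$ is the tautological one-form. Let $\Sigma$ be the support of its cohomology. By Nakayama's lemma, for a local holomorphic one-form $h$, the complex $(K,(dW-h)\wedge)$ is exact at $\bx$ if and only if $(\bx,h(\bx))\notin\Sigma$. Over the open set above, $\Sigma$ is the graph of $dW$. So it suffices to show that every component of $\Sigma$ has dimension at least $n$, while the part of $\Sigma$ over the complement has dimension less than $n$.

The direct image on $\Sym^nE_\tau$ of a vector bundle on $E_\Gamma$ is Cohen--Macaulay of codimension $|\Gamma|$. By \eqref{eq:gr}, $K^j$ has projective dimension at most $j$, and it vanishes for $j>n$. At the generic point of a component of $\Sigma$ of codimension greater than $n$, the term $\mathcal G^j$ would have depth greater than $n-j$, and the cohomology would have finite length. The acyclicity lemma \cite{PS} would then make $\mathcal G$ exact there, a contradiction. This proves the first bound.

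For the second, stratify $\Sym^nE_\tau$ by the types of the clusters. A stratum with $c$ clusters has dimension $c$. Locally, after translating $\mathsf t$ by $dW^{\rm reg}$, the complex $\mathcal G$ is the external product of the analogous complexes for the pairs $(K_\lambda,W_\lambda)$. For one cluster, contraction with $\sum_i\partial/\partial u_i$ shows that the fibre of the support over the origin lies in the hyperplane $\mathsf t(\sum_i\partial/\partial u_i)=0$. We claim that it is a proper subset of this hyperplane if the cluster has at least two points. The part of $\Sigma$ over the stratum then has dimension at most $c+(n-c)-1$, as required.

If all nonzero $\lambda_m$ equal $1$, then $K_\lambda$ is the logarithmic complex of a normal crossing divisor. The logarithmic form $dW_\lambda$ is nowhere zero, so the complex is exact and the claim holds.

Otherwise take $h=\sum_ih_{m(i)}du_i$, with constants $h_m$ that are generic subject to $\sum\lambda_mh_m=0$. We show that the polynomial sections of $K_\lambda$ are acyclic for $(dW_\lambda-h)\wedge$. Grade them by homogeneity in the $u_i$. This grading is bounded below, $h$ raises it by one and $dW_\lambda$ preserves it. So it suffices to show that the cohomology of $h\wedge$ is acyclic for $dW_\lambda\wedge$.

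The summand of $\Gamma$ in \eqref{eq:gr} is acyclic for $h\wedge$ unless the $h_m$ sum to zero along every string of $\Gamma$. By genericity this happens only if $\lambda=(l,\dots,l)$, with $k$ heights say, and $\Gamma$ consists of $l$ strings of length $k$. In that case $l\geq2$, and the residue along one such $\Gamma$ identifies the cohomology of $h\wedge$ with an $S_l$-isotypic part of the polynomial forms on $\CC^l$. It is represented by antisymmetrizations of forms $\varphi\,\omega_\Gamma$.

Two different forests of this kind differ in at least two edges, so only the term of $\Gamma$ itself contributes to the residue after we multiply by $dW_\lambda$. Two strings interact with total exponent $2(k-1)-2k=-2$. The induced differential is thus multiplication by $-2\sum_{I<J}d\log(u_I-u_J)$. Its anticommutator with contraction by the Euler field is $-l(l-1)\neq0$, so it is acyclic.
\end{proof}

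\subsection{Separating collisions}\label{sec:collisions}

\begin{prop}\label{prop:dense}
If $(\bx,0)\in\mathcal L$, then $\bx$ is a limit of equilibria.
\end{prop}
\begin{proof}
For any $\bx\in\Sym^nE_\tau$ put $Q(x)=\prod_i\theta(x-x_i)$, and consider the elliptic function $v=\partial_x\log(Q(x+z)/Q(x))$. Given $y$ and $N\geq1$ with $Q(y)Q(y+Nz)\neq0$, define near $x=y$
\[
Q_m(x)=Q(x+mz),\qquad v_m=\partial_x\log\frac{Q_{m+1}}{Q_m},\qquad\cD_m=(\partial_x-v_{m-1})\cdots(\partial_x-v_0).
\]
We call $\bx$ \emph{regular} if $\cD_N$ has no pole at $y$ for all such $y$ and $N$. Considering the flag of kernels of the $\cD_m$, we see that $\cD_N$ has no pole at $y$ if and only if there are holomorphic germs $f_1,\dots,f_N$ with
\begin{equation}\label{eq:Wr}
\Wr(f_1,\dots,f_m)=Q_m/Q_0,\qquad1\leq m\leq N.
\end{equation}
In that case $\cD_mf=\Wr(f_1,\dots,f_m,f)/\Wr(f_1,\dots,f_m)$, so $\cD_m$ has no pole if $Q_m(y)\neq0$. By division, the same holds for the segment of the product between any two nonvanishing $Q_m$.

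It is therefore enough to test regularity when $y+z,\dots,y+(N-1)z$ are the positions of a cluster. Moreover, a configuration near $\bx$ is regular if and only if its operators $\cD_N$, for the pairs $(y,N)$ given by the clusters of $\bx$, have no poles in fixed small discs. This is the vanishing of contour integrals, so the regular configurations form a closed analytic set $Z$.

Suppose that $Q_m$ has a simple zero coming from $x_i$, at which $Q_{m\pm1}$ do not vanish. Then the only singular term of $(\partial_x-v_m)(\partial_x-v_{m-1})$ there is a simple pole of $v_mv_{m-1}-v'_{m-1}$, and
\begin{equation}\label{eq:res}
\Res\,(v_mv_{m-1}-v'_{m-1})=\partial W/\partial x_i.
\end{equation}

\emph{Step 1: if $(\bx,0)\in\mathcal L$, then $\bx\in Z$.} Take configurations without collisions that tend to $\bx$ and along which $dW\to0$ in $T^*\Sym^nE_\tau$. On each cluster the power sums of the $u_i$ of a given height are local coordinates. So $\partial W/\partial x_i=g_{m(i)}(u_i)$, for polynomials $g_m$ of bounded degree that tend to zero. Replace $Q_m$ by $Q_me^{\gamma_m(x-y)}$, where $\gamma_m\to0$ and $\gamma'_{m+1}-2\gamma'_m+\gamma'_{m-1}=-g_m$. This cancels the residues \eqref{eq:res}, so the modified operators $\cD_N$ have no poles in the disc. On its boundary they converge to the operator $\cD_N$ of $\bx$. Hence $\bx\in Z$.

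\emph{Step 2: a formal arc in $Z$ through any $\bx\in Z$.} We look for $w=\exp\sum_{k\geq1}l_k(x)s^k$, with $l_k$ meromorphic and $l_k'$ elliptic, such that
\begin{equation}\label{eq:wave}
w(x+z)=\big(1+s(\partial_x-v)\big)w(x).
\end{equation}
Suppose that $l_1,\dots,l_k$ are found, and let $w$ be the corresponding truncation. Then the right-hand side equals $w(x+z)(1+gs^{k+1})$ modulo $s^{k+2}$, with $g$ elliptic, and we need $l_{k+1}(x+z)-l_{k+1}(x)=g(x)$. Put $\psi=e^{x/s}w$. Iterating, we get
\[
s^Ne^{-x/s}\cD_N\psi=w(x+Nz)\Big(1+s^{k+1}\sum_{m=0}^{N-1}g(x+mz)\Big)\mod s^{k+2}.
\]
Since $z$ is not torsion, on any orbit of translation by $z$ we can choose $y$ before, and $y+Nz$ after, all zeros of $Q$ and all poles of $g,l_1,\dots,l_k$. As $\cD_N$ has no pole at $y$, the polar parts of $g$ along the orbit sum to zero. So the equation for $l_{k+1}$ can be solved on polar parts with finite support in $E_\tau$. We realize these polar parts by translates of $\theta'/\theta$ and its derivatives. The remaining error is a constant, which we remove by adding a multiple of $x$. This constructs $w$.

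Put $\widetilde Q=Qw$. By \eqref{eq:Wr} and \eqref{eq:wave},
\begin{equation}\label{eq:Darboux}
\widetilde Q_m=Q_0\,s^me^{-x/s}\Wr(f_1,\dots,f_m,\psi).
\end{equation}
Working modulo a power of $s$ and taking $y$ before all poles of $w$ on its orbit, we see that all coefficients of $\widetilde Q$ are entire. Lattice translations multiply $w$ by constants. So the zeros of $\widetilde Q$ define a formal arc in $\Sym^nE_\tau$ through $\bx$, and $\widetilde Q$ is the associated theta product up to the exponential of a linear function, which does not affect $v$. Moreover, \eqref{eq:Darboux} gives
\[
\widetilde Q_m/\widetilde Q_0=\Wr(\widetilde f_1,\dots,\widetilde f_m),\qquad\widetilde f_i=f_i+s(f_iw'/w-f_i').
\]
The $\widetilde f_i$ are holomorphic at $y$, so the arc lies in $Z$.

\emph{Step 3: every multiple point of $\bx$ splits along this arc.} Put $u=x-y$, and let $Q_m$ vanish to order $d\geq1$ at $u=0$. Let $o_1<\dots<o_m$ be the orders of vanishing in the span of $f_1,\dots,f_m$, so that $\sum o_i=\binom m2+d$. Write
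\[
\prod_{i=1}^m(\kappa-o_i)=\sum_{j=0}^mc_j\,\kappa(\kappa-1)\cdots(\kappa-j+1),\qquad c_m=1,\quad c_{m-1}=-d.
\]
By \eqref{eq:Darboux}, the lowest homogeneous part of $\widetilde Q_m$ in $(u,s)$ is a nonzero multiple of
\[
s^me^{-u/s}\Wr(u^{o_1},\dots,u^{o_m},e^{u/s}),\qquad\text{hence of}\qquad s^d\sum_jc_j(u/s)^{j+d-m}.
\]
If the point does not split, the last expression is the $d$-th power of a linear form, necessarily $(u-s)^d$. Then $m\geq d$, $c_j=0$ for $j<m-d$, and $c_{m-d}=(-1)^d$. So $0,\dots,m-d-1$ are among the $o_i$, and $m-d$ is not. The value of $\sum o_i$ forces the others to be $m-d+1,\dots,m$. Evaluating at $\kappa=m-d$ now gives $c_{m-d}=(-1)^dd!$. Hence $d=1$.

\emph{Step 4: equilibria are dense in $Z$.} Suppose not. In the open subset of $Z$ outside their closure, choose $\bx$ with the largest number of distinct points. No multiple point of $\bx$ splits in a neighbourhood of $\bx$ in $Z$, so by the Nullstellensatz none splits along a formal arc in $Z$. By Step 3 all points of $\bx$ are simple.

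A cluster with at least two points would give, by \eqref{eq:Wr}, simple zeros of both $f_1$ and $\Wr(f_1,f_2)$. This is impossible: if the orders of vanishing in the span of $f_1,f_2$ are $1$ and $o\neq1$, then the Wronskian has order $o$. So all clusters are single points, and $\bx$ is an equilibrium by \eqref{eq:res}. This contradiction, together with Step 1, proves the proposition.
\end{proof}

\subsection{The spectrum}

\begin{theorem}\label{thm:spectrum}
Let $n\geq1$, let $0<|q|<1$, and let $z=\cxi\varepsilon$ be a non-torsion point of $E_\tau$. Put $\widetilde W=W+n^2\log\theta(z)-n\log z$. The set of joint eigenvalues of $(\overline G_{1,1},\overline G_{4,0})$ on $\cF_n$ is
\[
\Big\{-\frac{\hbar^2}{\varepsilon^2}\big(z\,\partial_z\widetilde W(\bx),\ \partial_\tau\widetilde W(\bx)\big)\Big\},
\]
where $\bx$ runs over the equilibria \eqref{eq:Bethe} of the $n$-particle elliptic Ruijsenaars--Schneider system. Likewise, the joint eigenvalues of $(\mathsf E_\delta,\mathsf E_{\rm pt})$ on the quantum cohomology of $(E\times\CC)^{[n]}$ are the values of $(\partial_z,\partial_\tau)\big(W+n(n-1)\log\theta(z)\big)$ at these equilibria.
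\end{theorem}
\begin{proof}
By \eqref{eq:C} and the proof of Corollary~\ref{cor:hilb}, we must show that the joint spectrum of $(\sC_z,\sC_\tau)$ is the set of values of $(\partial_zW,\partial_\tau W)$ at equilibria. By Proposition~\ref{prop:covector} these values lie in the joint spectrum. In particular there are finitely many of them.

Choose a line through $(z,\tau)$, with parameter $t$, such that $\sC(\partial_t)$ separates the points of the joint spectrum. Let $\mu$ be an eigenvalue of $\sC(\partial_t)$. Pull $K_{\rm tot}$ back to the line, reduce it modulo $t$ while keeping $dt$, and give it the differential $(dW-\mu\,dt)\wedge$. By Theorem~\ref{thm:mirror}, its hypercohomology is that of the cone of $\sC(\partial_t)-\mu$, which is nonzero. So this complex fails to be exact at some point $\bx\in\Sym^nE_\tau$.

In the coordinates of Section~\ref{sec:strings}, the complex is the cone of multiplication by the holomorphic function $\partial_tW^{\rm reg}-\mu$ on $(K,dW\wedge)$. Hence $\partial_tW^{\rm reg}(\bx)=\mu$, and $(K,dW\wedge)$ is not exact at $\bx$. By Propositions~\ref{prop:support} and~\ref{prop:dense}, $\bx$ is a limit of equilibria. At a critical point $\partial_tW$ does not depend on the choice of coordinates on the fibres, so it equals $\partial_tW^{\rm reg}$. Thus $\mu$ is a limit of values of $\partial_tW$ at equilibria. These values form a finite set, so $\mu$ is one of them.
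\end{proof}

By a \emph{quantum Miura transformation} we mean a formally convergent automorphism $\exp(\frac1\hbar[\overline M,\cdot\,])$, where $\overline M$ is an even quantum local functional.

\begin{cor}\label{cor:miura}
No quantum Miura transformation takes the quantum DR hierarchy of the elliptic curve, or its dispersionless limit, to its normally ordered classical limit. No such transformation takes the hierarchy to its dispersionless limit.
\end{cor}
\begin{proof}
Such a transformation acts on $\cF_n$ by conjugation, so it preserves characteristic polynomials. The classical limit of $\overline G_{4,0}$ is a multiple of $L$, which is nilpotent. For $n=2$, equation \eqref{eq:Bethe} says that $x_1-x_2$ is a half-period. Let $e_1,e_2,e_3$ be the values of $\wp$ at the half-periods. The eigenvalues of $\overline G_{4,0}$ on $\cF_2$ are
\[
-\frac{\hbar^2}{\varepsilon^2}\,\partial_\tau\log\big(\theta(z)^4(\wp(z)-e_i)\big)=-\hbar^2\,\partial_\tau(e_i+4\sG_2)+O(\varepsilon^2),\qquad i=1,2,3.
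\]
These are distinct functions of $\tau$ even at $\varepsilon=0$, which proves the first statement. On $\cF_1$ the eigenvalue is $-\frac{\hbar^2}{\varepsilon^2}\partial_\tau\log\theta(\cxi\varepsilon)$, which depends on $\varepsilon$. This proves the second.
\end{proof}

\begin{remark}
Every subgroup of order $n$ of $E_\tau$ is an equilibrium, since the summand in \eqref{eq:Bethe} is an odd function. So every isogeny of degree $n$ gives an explicit eigenvalue on $\cF_n$. For $n=2$ these are all the equilibria up to translation, and they give a direct check of the normalizations. By Proposition~\ref{prop:KZB}, the trace of $\sC_z$ on the invariant subspace spanned by $\xi_1a_1,\xi_1b_1,\xi_2$ is
\[
2\,\partial_z\log\frac{\theta(2z)}{\theta(z)^4}=\frac{2\wp''(z)}{\wp'(z)}=\sum_{i=1}^3\frac{\wp'(z)}{\wp(z)-e_i},
\]
which is the sum of the three values of $\partial_zW$.
\end{remark}

\begin{remark}
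In the dispersionless limit we have $W=-n(n-1)\log z-z^2\sum_{i<j}\wp(x_i-x_j)+O(z^4)$. The Bethe equations then become $\sum_{j\neq i}\wp'(x_i-x_j)=0$. These describe the equilibria of the elliptic Calogero--Moser system, that is, the locus of Airault, McKean and Moser \cite{AMM} formed by the poles of elliptic solutions of the KdV equation. Our proof of completeness uses $z\neq0$, and we do not claim it for the limiting equations.
\end{remark}

\end{document}
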